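\documentclass[reqno]{amsart}
\usepackage{amsthm,amsmath,amssymb,mathrsfs,esint}
\usepackage[T1]{fontenc}
\allowdisplaybreaks

\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\math{N}}
\renewcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\bL}{\mathscr{L}}
\newcommand{\cJ}{\mathscr{J}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Rad}{\operatorname{Rad}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\swapnumbers\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

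\title{On singular Radon transforms in UMD spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Martingale representations show that Calder\'on--Zygmund operators are bounded on $L^p(\R^d;X)$ for every UMD space $X$. For singular integrals along curves and surfaces, starting with the Hilbert transform along the parabola, such bounds have required $X$ to be an interpolation space with a Hilbert endpoint. We remove this hypothesis. Polynomial singular Radon transforms on nilpotent groups, as well as the general operators of Christ, Nagel, Stein and Wainger, are bounded on $L^p(X)$ for every UMD space $X$ and every $p\in(1,\infty)$. The decay that usually comes from Plancherel's theorem is obtained from martingale cotype.
\end{abstract}

\section{Introduction}

By theorems of Burkholder \cite{Burk} and Bourgain \cite{Bou83}, the Hilbert transform is bounded on $L^p(\R;X)$, $1<p<\infty$, exactly when martingale differences in the Banach space $X$ are unconditional (UMD). Other Calder\'on--Zygmund operators need no further condition on $X$, because they can all be built from martingale operations. This was shown by Figiel \cite{Fig}, and it is among the main uses of Hyt\"onen's dyadic representation theorem \cite{A2}; see \cite[Chapter 12]{HNVW3}. In the note \cite{Sense} that prompted the present work, Hyt\"onen asks how little must be assumed for such a representation, and he closes with the consequences for UMD spaces. His operators have a continuous kernel off the diagonal, with a logarithmic Dini condition. For the scalar $T(1)$ theorem, Li \cite{Li} has since reduced this to the plain Dini condition.

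There is a second large family of singular integrals, whose kernels are not functions at all. Its simplest member is the Hilbert transform along the parabola,
\begin{equation}\label{eq:parabola}
  f\mapsto\operatorname{p.v.}\int_{\R}f(x_1-t,x_2-t^2)\frac{\ud t}{t}.
\end{equation}
The scalar theory of these \emph{singular Radon transforms} was developed by Stein and Wainger \cite{SW} and others on $\R^d$, by Christ \cite{Christ} and Ricci and Stein \cite{RS1,RS2} on nilpotent groups, and by Christ, Nagel, Stein and Wainger \cite{CNSW} for general curved families of submanifolds. We show that the UMD property is enough for this family too. The precise statements are Theorems \ref{thm:nil} and \ref{thm:CNSW}.

Let us recall what was known. Rubio de Francia, Ruiz and Torrea \cite{RRT} obtained $\ell^q$-valued bounds for Hilbert transforms along curves. Hyt\"onen \cite{Aniso} and Hong and Liu \cite{HL} treated more general UMD spaces, under hypotheses which include that $X$ arises by complex interpolation from a Hilbert space. The reason for this hypothesis is easy to see. Following \cite{DR}, write \eqref{eq:parabola} as $\sum_kT^k$, where $T^k$ retains, at each scale of the curve, the frequencies that are $2^k$ times higher than that scale. Martingale methods bound $T^k$ by a power of $k$ in any UMD space, while curvature and Plancherel's theorem give exponential decay in a Hilbert space. One then interpolates. Rubio de Francia \cite{RdF} asked whether every UMD space lies between a Hilbert space and another UMD space; nothing below depends on the answer. As far as we know, even the boundedness of \eqref{eq:parabola} was open for general UMD spaces.

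Without a Hilbert endpoint, there are four questions to settle:
\begin{enumerate}
\item What replaces the dyadic representation on a nilpotent group?
\item Where does the decay at a single scale come from?
\item Why does this decay survive the summation over all scales?
\item What can be done when there is no group?
\end{enumerate}
In outline, our answers are the following:
\begin{enumerate}
\item We use the martingale generated by a product of independent random isometries. It gives a bound logarithmic in the roughness of a kernel.
\item We regard the orbit of a vector along the curve as a dyadic martingale in the \emph{parameter} of the curve. Curvature prevents its averages from being much larger than its next few differences. Martingale cotype then forces exponential growth of the averages. Since they are bounded, the first one must be small.
\item A transference argument turns the sum over scales into a single scale with values in a larger UMD space.
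\item The martingale in the first answer needs no commutation relations. It therefore tolerates the errors in a nilpotent approximation.
\end{enumerate}

The second step is the main new point. Gaining a fixed factor at each of many scales from the geometry of a Banach space is an idea that appears in Lafforgue's work on strong property (T) \cite{Laf}, and in the work of Oppenheim \cite{Opp} and de Laat and de la Salle \cite{LS}. Lafforgue and Naor \cite{LN} used martingale cotype to prove Poincar\'e inequalities on the Heisenberg group. In time-frequency analysis, Chang, Jiao, Os\k{e}kowski and Wu \cite{CJOW} recently used it to avoid an interpolation hypothesis for Walsh--Fourier series. Our logarithmic bound is a relative of the translation lemmas of Bourgain \cite{Bou86} and Figiel \cite{Fig}. The transference steps follow the pattern of \cite{CW}, and the use of free nilpotent models is classical \cite{RS2,CNSW}.

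The theorems are stated in \S\ref{sec:setup}. In \S\ref{sec:kernel} we simplify the kernel, and in \S\ref{sec:groups} we introduce the model groups. The first three questions are answered in \S\ref{sec:mart}, \S\ref{sec:one} and \S\ref{sec:many}. The proof of Theorem \ref{thm:nil} is completed in \S\ref{sec:concl}, and Theorem \ref{thm:CNSW} is proved in \S\ref{sec:var}.

\section{Set-up and statement of the theorems}\label{sec:setup}

All Banach spaces are complex. The UMD constant $\beta_Y$ of a space $Y$ is the least number such that
$\|\sum\pm d_m\|_{L^2(Y)}\leq\beta_Y\|\sum d_m\|_{L^2(Y)}$
for all finite martingale difference sequences and all signs. We write $\varepsilon_m$ for independent random signs, $\E_m$ for the conditional expectations of a filtration, and $\D_m:=\E_m-\E_{m-1}$. Besides Kahane's contraction principle, we use the following standard facts about a UMD space $Y$; see \cite[Chapter 4]{HNVW1} and \cite{Pis}.
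\begin{enumerate}
\item[(U1)] $Y$ is reflexive and $\beta_{Y^*}=\beta_Y$. Closed subspaces of $L^2(S;Y)$ have UMD constant at most $\beta_Y$, and $L^p(S;Y)$ is UMD for $1<p<\infty$.
\item[(U2)] (Stein's inequality.) $\|\sum\varepsilon_m\E_{m-1}f_m\|_{L^2(Y)}\leq\beta_Y\|\sum\varepsilon_mf_m\|_{L^2(Y)}$.
\item[(U3)] (Martingale cotype.) There are $q\in[2,\infty)$ and $C<\infty$ such that, for all filtrations, all $F\in L^q(Y)$ and all $m$,
\[
  \sum_{k=1}^m\|\D_kF\|_{L^q(Y)}^q\leq C\|\E_mF\|_{L^q(Y)}^q.
\]
\end{enumerate}
In (U3), one can choose $q$ and $C$ to depend only on an upper bound for $\beta_Y$. Otherwise, the $\ell^2$-sum of a countable family of counterexamples would be a UMD space that fails (U3).

\begin{definition}
A function $K:\R^n\setminus\{0\}\to\C$ is a \emph{Dini kernel} if
\[
  |K(t)|\leq|t|^{-n},\qquad\Big|\int_{r<|t|<R}K(t)\ud t\Big|\leq1\quad(0<r<R<\infty),
\]
and
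\[
  |K(t)-K(t')|\leq\omega\Big(\frac{|t-t'|}{|t|}\Big)|t|^{-n}\qquad(|t-t'|\leq\tfrac12|t|)
\]
for an increasing function $\omega\geq0$ with $\int_0^{1/2}\omega(u)\ud u/u\leq1$.
\end{definition}

A map $P$ from $\R^n$ to a connected, simply connected nilpotent Lie group is a \emph{polynomial} of degree at most $D$ if $\log P$ is one. Representations are always strongly continuous, and integrals of operators are taken in the strong sense.

\begin{theorem}\label{thm:nil}
Let $G$ be a connected, simply connected nilpotent Lie group of step $S$, and let $P:\R^n\to G$ be a polynomial of degree at most $D$. Let $\pi$ be a representation of $G$ on a UMD space $Y$ with $\sup_g\|\pi(g)\|\leq M$. Then
\[
  \Big\|\int_{r<|t|<R}\pi(P(t))K(t)\ud t\Big\|_{\bL(Y)}\leq C(n,D,S,M,\beta_Y)
\]
for all Dini kernels $K$ and all $0<r<R<\infty$.
\end{theorem}

Next, let $\gamma_t(x)\in\R^d$ be a smooth function of $(x,t)$ near $(x_0,0)\in\R^d\times\R^n$, with $\gamma_0(x)=x$. As in \cite[Section 8]{CNSW}, there are unique smooth vector fields $\X_\alpha$, $\alpha\in\N^n\setminus\{0\}$, such that
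\begin{equation}\label{eq:expansion}
  \gamma_t(x)=\exp\Big(\sum_{0<|\alpha|\leq N}t^\alpha\X_\alpha\Big)(x)+O(|t|^{N+1})\qquad\text{for every }N.
\end{equation}
Indeed, $\X_\alpha$ is the Taylor coefficient of $t^\alpha$ in
$\gamma_t-\exp(\sum_{0<|\alpha'|<|\alpha|}t^{\alpha'}\X_{\alpha'})$.
This recursion also shows that the fields depend smoothly on any additional parameters. We call $\gamma$ \emph{curved} at $x_0$ if the $\X_\alpha$ and their iterated commutators span $\R^d$ at $x_0$. This is one of the equivalent forms of the curvature condition of \cite{CNSW}.

\begin{theorem}\label{thm:CNSW}
Let $\gamma$ be curved at $x_0$. There are a neighbourhood $\mathcal O$ of $x_0$ and a number $R_0>0$ such that, for every UMD space $X$ and every $p\in(1,\infty)$,
\[
  \Big\|x\mapsto\int_{r<|t|<R}f(\gamma_t(x))K(t)\ud t\Big\|_{L^p(\mathcal O;X)}
  \leq C(\gamma,p,\beta_X)\|f\|_{L^p(\R^d;X)}
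\]
for all Dini kernels $K$ and all $0<r<R\leq R_0$.
\end{theorem}

\begin{corollary}
Let $p\in(1,\infty)$. The following conditions on a Banach space $X$ are equivalent:
\begin{enumerate}
\item\label{it:umd} $X$ is a UMD space.
\item\label{it:par} The truncations of \eqref{eq:parabola} are uniformly bounded on $L^p(\R^2;X)$.
\item\label{it:pol} For all $n,d,D$, the operators $f\mapsto\int_{r<|t|<R}f(x-P(t))K(t)\ud t$ are bounded on $L^p(\R^d;X)$, uniformly in $r,R$, in the Dini kernel $K$, and in the polynomial $P:\R^n\to\R^d$ of degree at most $D$.
\end{enumerate}
Under these conditions, the oscillatory singular integrals
\[
  f\mapsto\int_{r<|x-y|<R}e^{i\Phi(x,y)}K(x-y)f(y)\ud y
\]
are bounded on $L^p(\R^n;X)$, uniformly in $r,R,K$ and in the real polynomial $\Phi$ of degree at most $D$.
\end{corollary}

\begin{proof}
Theorem \ref{thm:nil}, applied to translations, shows that \eqref{it:umd} implies \eqref{it:pol}, which contains \eqref{it:par}. Testing \eqref{it:par} on $f(x_1)\eta(x_2/\Lambda)$ with $\eta\in C_c^\infty(\R)$ and letting $\Lambda\to\infty$, we bound the truncated Hilbert transforms on $L^p(\R;X)$. This gives \eqref{it:umd} by \cite{Bou83}.

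For the last claim, consider the pairs $(t,Q)$, where $t\in\R^n$ and $Q$ is a real polynomial on $\R^n$ of degree at most $D$. They form a nilpotent group under $(t,Q)(t',Q')=(t+t',Q+Q'(\cdot-t))$, which acts isometrically by $\pi(t,Q)f=e^{iQ}f(\cdot-t)$. Take $P(t)=(t,\Phi(\cdot,\cdot-t))$ in Theorem \ref{thm:nil}.
\end{proof}

\begin{remark}
The bound in Theorem \ref{thm:nil} does not depend on the dimension of $G$ or on the coefficients of $P$. In both theorems, the uniformity in the truncations gives strong convergence of the principal value whenever it converges on a dense subspace. We do not use the scalar-valued cases of either theorem, and we make no attempt to optimise the dependence on the UMD constant.
\end{remark}

\section{Reduction to Lipschitz pieces}\label{sec:kernel}

Let $Q_0:=[-1,1)^n$. For a function $a$ on $Q_0$, we denote by $\|a\|_{\Lip}$ the sum of its supremum norm and its Lipschitz constant. The next lemma uses the doubly exponential grouping of scales by which Li \cite{Li} reached the Dini condition.

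\begin{lemma}\label{lem:kernel}
Let $j_*\in\N$, and let $\Xi:2^{-j_*}Q_0\to\bL(Y)$ be strongly continuous with $\|\Xi(t)\|\leq1$. Suppose that
\begin{equation}\label{eq:goal}
  \Big\|\sum_{j\in\cJ}\int_{Q_0}a^j(t)\Xi(2^{-j}t)\ud t\Big\|\leq C_0\log\lambda
\end{equation}
whenever $\lambda\geq2$, $\cJ$ is a finite set of integers $j\geq j_*$, and the scalar functions $a^j$ satisfy
\begin{equation}\label{eq:amp}
  \int_{Q_0}a^j=0,\qquad\|a^j\|_\infty\leq1,\qquad\|a^j\|_{\Lip}\leq\lambda.
\end{equation}
Then $\|\int_{r<|t|<R}\Xi(t)K(t)\ud t\|\leq C_n(1+C_0)$ for all Dini kernels $K$ and all $0<r<R\leq2^{-j_*}$.
\end{lemma}

\begin{proof}
Take a smooth $\eta$ that equals $1$ for $|t|\leq\frac14$ and vanishes for $|t|\geq\frac12$, and let $K^j(t):=K(t)(\eta(2^jt)-\eta(2^{j+1}t))$. For suitable $j_*\leq j_0\leq j_1$, the truncated kernel differs from $\sum_{j=j_0}^{j_1}K^j$ by a function of $L^1$ norm at most $C_n$. For the same reason, the numbers $c_j:=\sum_{i=j_0}^j\int K^i$ are bounded by $C_n$. Put $c_{j_0-1}:=0$.

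Let $\zeta\geq0$ be smooth, of integral one and supported in $|t|\leq\frac14$, and write $\zeta^j(t):=2^{jn}\zeta(2^jt)$. Define $a^j$ by
\[
  2^{jn}a^j(2^jt)=K^j(t)-c_j\zeta^j(t)+c_{j-1}\zeta^{j-1}(t).
\]
The sum of the right-hand sides is $\sum K^j-c_{j_1}\zeta^{j_1}$, so it suffices to bound the sum in \eqref{eq:goal} for these $a^j$. They are uniformly bounded, have integral zero, vanish for $|t|\geq\frac12$, and satisfy
\[
  |a^j(t)-a^j(t')|\leq C_n\omega(8|t-t'|)+C_n|t-t'|\qquad(|t-t'|\leq\tfrac1{16}).
\]
Now expand
\[
  a^j=a^j*\zeta^4+\sum_{m\geq2}a^j*(\zeta^{2^{m+1}}-\zeta^{2^m}),
\]
and put $w_m:=\omega(2^{1-2^m})+2^{-2^m}$. The $m$th term has integral zero, supremum norm at most $C_nw_m$, and Lipschitz norm at most $C_n2^{2^{m+1}}w_m$. By \eqref{eq:goal}, it contributes at most $C_nC_02^mw_m$, and the first term contributes at most $C_nC_0$. Finally, $\sum_m2^mw_m\leq C+C\int_0^{1/2}\omega(u)\ud u/u$.
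\end{proof}

\section{Graded groups and approximate representations}\label{sec:groups}

We identify a simply connected nilpotent group $G$ with its Lie algebra through the exponential map. The group law is then polynomial, the identity is $0$, the inverse of $g$ is $-g$, and Lebesgue measure is a two-sided Haar measure. We call $G$ \emph{graded} if it has a basis with positive integer weights such that the dilations $\delta_r$, which multiply a basis vector of weight $w$ by $r^w$, are automorphisms. Let $|g|$ be the Euclidean norm in this basis and $B_\lambda:=\{|g|\leq\lambda\}$. Note that $|\delta_rg|\leq r|g|$ for $r\leq1$.

For a measure $\nu$ on $G$, we write $\|\nu\|$ for its total variation, $\nu_r$ for its image under $\delta_r$, and $\check\nu$ for its image under inversion. The point mass at $g$ is $[g]$. Functions are identified with measures, and $\|\nu\|_{1,1}:=\|\nu\|_{L^1}+\|\nabla\nu\|_{L^1}$. Fix an even function $\phi\geq0$ in $C_c^\infty(B_1)$ of integral one.

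Translations are volume-preserving polynomial maps. Hence there is a constant $b_0$ such that, if $\lambda\geq2$, $g\in B_\lambda$ and $\nu\in C_c^\infty(B_\lambda)$, then $[g]*\nu$ and $\nu*[g]$ are supported in $B_{\lambda^{b_0}}$ and
\begin{align}
  \|[g]*\nu\|_{1,1}+\|\nu*[g]\|_{1,1}&\leq\lambda^{b_0}\|\nu\|_{1,1},\label{eq:G1}\\
  \|[g]*\nu-\nu\|+\|\nu*[g]-\nu\|&\leq\lambda^{b_0}|g|\,\|\nu\|_{1,1}.\label{eq:G2}
\end{align}
The second bound follows by differentiating along the subgroup $s\mapsto sg$. Applying it to $\phi$ and dilating, we get
\begin{equation}\label{eq:G3}
  \|\phi_R*\nu\|+\|\nu*\phi_R\|\leq C\lambda R^{-1}\|\nu\|
  \qquad\text{if }R\geq1,\ \supp\nu\subseteq B_\lambda,\ \textstyle\int\nu=0.
\end{equation}
Moreover, $1+C|gh|\leq(1+C|g|)(1+C|h|)$ on $B_1\times B_1$. By induction, there is $c>0$ such that
\begin{equation}\label{eq:G4}
  |g_1\cdots g_k|\leq2\sum_i|g_i|\qquad\text{whenever }\sum_i|g_i|\leq c.
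\end{equation}

Given $U:G\to\bL(Y)$, we write
\[
  U(\nu):=\int U(g)\ud\nu(g),\qquad U_j:=U\circ\delta_{2^{-j}}.
\]

\begin{definition}\label{def:approx}
Let $U$ be a strongly continuous map from $G$ to the invertible isometries of $Y$, with $U(0)=I$ and $U(g^{-1})=U(g)^{-1}$. It is an \emph{approximate representation} if there is $b\geq1$ such that
\begin{equation}\label{eq:AR}
\begin{split}
  &\|U_j(g)U_j(\nu)-U_j([g]*\nu)\|+\|U_j(\nu)U_j(g)-U_j(\nu*[g])\|\\
  &\qquad\leq\lambda^b2^{-j}|g|\,\|\nu\|_{1,1}
\end{split}
\end{equation}
whenever $\lambda\geq2$, $2^j\geq\lambda^b$, $g\in B_\lambda$ and $\nu\in C_c^\infty(B_\lambda)$.
\end{definition}

For an isometric representation, the left side of \eqref{eq:AR} vanishes for all $j$, and we take $b=1$. This is the only case needed for Theorem \ref{thm:nil}. In \S\S\ref{sec:mart}--\ref{sec:many}, all constants, including the exponents in $\lambda^{O(1)}$ and $2^{O(k)}$, depend only on the group, on $n$, on $b$, and on an upper bound for the UMD constant.

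Our model group $G_N$ is defined as follows. Take the free Lie algebra on generators $e_\alpha$ of weight $|\alpha|$, where $\alpha\in\N^n$ and $0<|\alpha|\leq N$, and divide by all terms of weight greater than $N$. The polynomial
\[
  P_N(t):=\sum_{0<|\alpha|\leq N}t^\alpha e_\alpha
\]
satisfies $P_N(rt)=\delta_rP_N(t)$. For a scalar function $a$ on $Q_0$, let $\mu_a$ be the image of $a(t)\ud t$ under $P_N$.

\section{The martingale model}\label{sec:mart}

The following inequality plays the part of the estimates for dyadic shifts. It assumes no algebraic relation between the isometries.

\begin{lemma}\label{lem:mart}
Let $Y$ be UMD. For $m=1,\dots,\bar m$, let $\sigma^m$ be a probability measure on $G$, and let $V_m$ be a strongly continuous map from $G$ to the invertible isometries of $Y$. Let $\xi_m,\xi_m'$ be scalar functions bounded by $1$, with $\sigma^m$-integral zero. Put
\begin{align*}
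  \mathsf A_m&:=\int V_m\ud\sigma^m,&\mathsf A_m'&:=\int V_m^{-1}\ud\sigma^m,\\
  \mathsf D_m&:=\int\xi_mV_m\ud\sigma^m,&\mathsf D_m'&:=\int\xi_m'V_m^{-1}\ud\sigma^m.
\end{align*}
Then
\[
  \Big\|\sum_{m=1}^{\bar m}\mathsf A_{\bar m}'\cdots\mathsf A_{m+1}'\mathsf D_m'\mathsf D_m\mathsf A_{m+1}\cdots\mathsf A_{\bar m}\Big\|\leq16\beta_Y^4.
\]
\end{lemma}

\begin{proof}
Regard $V_m,\xi_m,\xi'_m$ as functions of the $m$th coordinate of the product probability space, with its natural filtration. For unit vectors $y\in Y$ and $y^*\in Y^*$, let
\[
  F:=V_1\cdots V_{\bar m}y,\qquad F^*:=((V_1\cdots V_{\bar m})^{-1})^*y^*.
\]
Both have norm one everywhere. They are strongly measurable, since $F$ is continuous and $F^*$ is weakly continuous. By independence and the cancellation of $\xi_m$ and $\xi_m'$,
\begin{align*}
  \E_{m-1}(\xi_m\D_mF)&=V_1\cdots V_{m-1}\mathsf D_m\mathsf A_{m+1}\cdots\mathsf A_{\bar m}y,\\
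  \E_{m-1}(\xi_m'\D_mF^*)&=((V_1\cdots V_{m-1})^{-1})^*(\mathsf A_{\bar m}'\cdots\mathsf A_{m+1}'\mathsf D_m')^*y^*.
\end{align*}
When these are paired, the random factors cancel. The sum in the lemma, tested on $y$ and $y^*$, therefore equals
\[
  \E\Big\langle\sum_m\varepsilon_m\E_{m-1}(\xi_m\D_mF),\sum_m\varepsilon_m\E_{m-1}(\xi_m'\D_mF^*)\Big\rangle.
\]
By (U2), the contraction principle and the UMD inequality, each of the two sums has $L^2$ norm at most $4\beta_Y^2$.
\end{proof}

\begin{lemma}\label{lem:log}
Let $U$ be an approximate representation of a graded group on a UMD space. Let $\lambda\geq2$ and $J\in\N$, and let $\nu^0,\dots,\nu^J\in C_c^\infty(B_\lambda)$ satisfy
\[
  \int\nu^j=0,\qquad\|\nu^j\|\leq1,\qquad\|\nu^j\|_{1,1}\leq\lambda.
\]
Then $\|\sum_{j=0}^JU_j(\nu^j)\|\leq C\log\lambda$, with $C$ independent of $J$.
\end{lemma}

\begin{proof}
Fix $J$, and let $M(\lambda)\leq J+1$ be the best bound for all such families. We will prove that
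\begin{equation}\label{eq:recursion}
  M(\lambda)\leq C\log\lambda+\lambda^{-1}M(\lambda^{C})
\end{equation}
for some $C\geq2$ independent of $J$. This suffices. When \eqref{eq:recursion} is iterated, the remainder tends to zero, and we obtain
\[
  M(\lambda)\leq C\log\lambda\Big(1+\sum_{i\geq1}C^i2^{-C^{i-1}}\Big).
\]

By \eqref{eq:G3}, we can choose $R=\lambda^{O(1)}$ so that $\|\phi_R*\nu^j\|\leq1/(2\lambda)$. Choose $\Lambda=\lambda^{O(1)}$ so that $\phi_R$ and all $\nu^j$ are supported in $B_\Lambda$. Let $L:=\lceil C_1\log_2\lambda\rceil$, where $C_1$ is large. The terms with $j<L$ contribute at most $L$. Split the other indices into $L$ arithmetic progressions of difference $L$, and consider one of them, $j_1<\dots<j_{\bar m}$.

We apply Lemma \ref{lem:mart} with
\[
  V_m:=U_{j_m},\qquad
  \sigma^m:=\tfrac14\big(|\nu^{j_m}|+\phi_R+(3-\|\nu^{j_m}\|)[0]\big),
\]
and with $\xi_m,\xi_m'$ the densities of $\frac14\nu^{j_m}$ and $\frac14([0]-\phi_R)$ relative to $\sigma^m$. Then
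\[
  4\mathsf D_m=U_{j_m}(\nu^{j_m}),\qquad4\mathsf D_m'=U_{j_m}([0]-\phi_R),
\]
and, for $i>m$,
\[
  \mathsf A_i=U_{j_m}(\sigma^i_{2^{-(i-m)L}}),\qquad
  \mathsf A_i'=U_{j_m}(\check\sigma^i_{2^{-(i-m)L}}).
\]
Define
\begin{align*}
  \tau^m&:=\sigma^{m+1}_{2^{-L}}*\sigma^{m+2}_{2^{-2L}}*\dots*\sigma^{\bar m}_{2^{-(\bar m-m)L}}\qquad(\tau^{\bar m}:=[0]),\\
  \tilde\nu^{j_m}&:=\check\tau^m*(\nu^{j_m}-\phi_R*\nu^{j_m})*\tau^m.
\end{align*}
By \eqref{eq:G4}, the probability measure $\tau^m$ and its partial products are supported in $B_{4\Lambda2^{-L}}\subseteq B_1$.

We claim that
\begin{equation}\label{eq:absorb}
  \|16\mathsf A_{\bar m}'\cdots\mathsf A_{m+1}'\mathsf D_m'\mathsf D_m\mathsf A_{m+1}\cdots\mathsf A_{\bar m}-U_{j_m}(\tilde\nu^{j_m})\|\leq\lambda^{O(1)}2^{-j_m},
\end{equation}
with an exponent independent of $C_1$. To see this, start from $U_{j_m}(\nu^{j_m})$ and absorb the other factors one at a time, using \eqref{eq:AR}. By \eqref{eq:G1}, the functions that arise have support radius and $(1,1)$-norm at most $\lambda^{O(1)}$. Thus \eqref{eq:AR} applies if $C_1$ is large, since $j_m\geq L$. The factors $\mathsf A_i$ and $\mathsf A_i'$ involve only elements with $|g|\leq\Lambda2^{-(i-m)L}$, so the errors are summable in $i$. This proves \eqref{eq:absorb}.

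We sum \eqref{eq:absorb} over $m$ and over the $L$ progressions. For large $C_1$, Lemma \ref{lem:mart} gives
\[
  \Big\|\sum_{j=L}^JU_j(\tilde\nu^j)\Big\|\leq CL+\lambda^{O(1)}2^{-L}\leq C\log\lambda.
\]
The differences $\nu^j-\tilde\nu^j$ are smooth, have integral zero, and have support radius and $(1,1)$-norm at most $\lambda^{O(1)}$. By \eqref{eq:G2} and the choice of $R$,
\[
  \|\nu^j-\tilde\nu^j\|\leq\lambda^{O(1)}2^{-L}+\frac1{2\lambda}\leq\frac1\lambda.
\]
Hence the functions $\lambda(\nu^j-\tilde\nu^j)$ satisfy the hypotheses of the lemma with $\lambda^C$ in place of $\lambda$. This proves \eqref{eq:recursion}.
\end{proof}

\section{The gain at a single scale}\label{sec:one}

For a representation $\pi$, we write $\mathrm d\pi$ for the derived action of the Lie algebra on the dense subspace of smooth vectors. We first use Lemma \ref{lem:log} to construct operators that act like Riesz transforms.

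\begin{lemma}\label{lem:riesz}
Let $\Gamma$ be the free nilpotent group of step $N$ on finitely many generators $E_\iota$, all of weight one. Let $\varrho$ be an isometric representation of $\Gamma$ on a UMD space $Z$. There are operators $R_0,R_\iota\in\bL(Z)$ such that, for all smooth vectors $z$ and all $u\in\Gamma$,
\begin{gather}
  z=R_0z+\sum_\iota R_\iota\,\mathrm d\varrho(E_\iota)z,\qquad
  \|R_\iota\,\mathrm d\varrho(E_{\iota'})z\|\leq C\|z\|,\label{eq:riesz1}\\
  \|R_0(\varrho(u)-I)\|+\|R_\iota(\varrho(u)-I)\|\leq C\min(1,|u|)^{1/(2N)}.\label{eq:riesz2}
\end{gather}
\end{lemma}

\begin{proof}
For $\eta\in C_c^\infty(\Gamma)$, let $\eta*E:=\frac{\mathrm d}{\mathrm dh}\big|_{h=0}\eta*[hE]$. This function has integral zero, and it is the negative of the left-invariant derivative of $\eta$ along $E$. Also $\varrho(\eta*E)=\varrho(\eta)\mathrm d\varrho(E)$ on smooth vectors, and $(\eta*E_\iota)_r=r\,\eta_r*E_\iota$.

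The function $\phi_{1/2}-\phi$ has integral zero, so it is the Euclidean divergence of a smooth, compactly supported vector field. Expand this field in a basis of left-invariant fields. These are divergence-free, and each is a linear combination of products of the $E_\iota$. Hence
\[
  \phi_{1/2}-\phi=\sum_\iota\eta^\iota*E_\iota\qquad\text{for some }\eta^\iota\in C_c^\infty(\Gamma).
\]
Put $R_0:=\varrho(\phi)$ and $R_\iota:=\sum_{k\geq0}2^{-k}\varrho(\eta^\iota_{2^{-k}})$. The identity in \eqref{eq:riesz1} is the telescoping sum of the dilates of the last formula, since $\varrho(\phi_r)z\to z$ as $r\to0$. Next,
\[
  R_\iota\,\mathrm d\varrho(E_{\iota'})z=\sum_{k\geq0}\varrho((\eta^\iota*E_{\iota'})_{2^{-k}})z,
\]
and Lemma \ref{lem:log} bounds the partial sums by $C\|z\|$. Finally, \eqref{eq:G2} gives
\[
  \|R_\iota(\varrho(u)-I)\|\leq C\sum_{k\geq0}2^{-k}\min(1,2^{Nk}|u|)\leq C\min(1,|u|)^{1/(2N)}.
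\]
The bound for $R_0$ is a direct consequence of \eqref{eq:G2}.
\end{proof}

The next lemma is our substitute for van der Corput's lemma.

\begin{lemma}\label{lem:smooth}
Let $\pi$ be an isometric representation of $G_N$ on a UMD space $Z$. There is $\theta\in(0,1)$ such that
\[
  \Big\|\int_{Q_0}a(t)\pi(P_N(t))(\pi(u)-I)\ud t\Big\|_{\bL(Z)}\leq C\|a\|_{\Lip}|u|^\theta
\]
for all $u\in G_N$ and all Lipschitz functions $a:Q_0\to\bL(Z)$.
\end{lemma}

\begin{proof}
Write $P:=P_N$. Fix a smooth unit vector $z$, and put
\[
  F(t):=\pi(P(t))(\pi(u)-I)z.
\]
We equip $Q_0$ with normalised Lebesgue measure and its dyadic filtration, and we take $q$ from (U3). The proof compares $\|\E_mF\|_q$ with the norms of the later differences of $F$.

\emph{Step 1: a representation for each cube.} We have
\[
  \partial_iF(t)=\mathrm d\pi(V_i(t))F(t),
\]
where $V_i(t)$ is the derivative of $t'\mapsto P(t')P(t)^{-1}$ in the $i$th variable at $t'=t$. By homogeneity, $V_i$ is a polynomial of degree less than $N$. The coefficients of $V_1,\dots,V_n$ generate the whole Lie algebra. Indeed, suppose that they lie in a subalgebra. The path $s\mapsto P(st)$ starts at the identity and has its logarithmic derivative in this subalgebra, so it stays in the corresponding subgroup. The subalgebra thus contains every $P(t)$, and hence every $e_\alpha$.

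Let $Q=t_Q+\ell[0,1)^n$ be a dyadic subcube of $Q_0$ of generation $m$, so that $\ell=2^{1-m}$. Write
\[
  \ell V_i(t_Q+\ell s)=\sum_{|\alpha|<N}s^\alpha v^Q_{i\alpha}.
\]
Let $\Gamma$ be the free nilpotent group of step $N$ on generators $E_{i\alpha}$, where $1\leq i\leq n$ and $|\alpha|<N$. Let $h_Q:\Gamma\to G_N$ be the homomorphism with $h_Q(E_{i\alpha})=v^Q_{i\alpha}$. We apply Lemma \ref{lem:riesz} to $\varrho:=\pi\circ h_Q$; the constants do not depend on $Q$.

The coefficients of $V_i$ are linear combinations of the $v^Q_{i\alpha}$, with factors of size $O(2^{Nm})$. Taking commutators of length at most $N$, we see that each $v\in G_N$ equals $h_Q(\tilde v)$ for some $\tilde v$ with $|\tilde v|\leq C2^{N^2m}|v|$. Now
\[
  F(t)=(\pi(u_t)-I)\pi(P(t))z,\qquad u_t:=P(t)uP(t)^{-1},
\]
and $|u_t|\leq C|u|$ for $t\in Q_0$. Thus \eqref{eq:riesz2} shows that
\begin{equation}\label{eq:small}
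  \|R_0F(t)\|+\|R_{i\alpha}F(t)\|\leq C\kappa_m,\qquad\kappa_m:=\min(1,2^{N^2m}|u|)^{1/(2N)}.
\end{equation}

\emph{Step 2: averages are controlled by differences.} Let $f(s):=F(t_Q+\ell s)$ on $[0,1)^n$, and let $w:=\int f$ be the average of $F$ over $Q$. Choose functions $b_\alpha\in C_c^\infty((0,1)^n)$ that are dual to the monomials of degree less than $N$: the integral $\int s^{\alpha'}b_\alpha$ is $1$ if $\alpha'=\alpha$, and $0$ otherwise. Since $\partial_if=\sum_{\alpha'}s^{\alpha'}\mathrm d\varrho(E_{i\alpha'})f$, integration by parts gives
\[
  -\int(\partial_ib_\alpha)f=\mathrm d\varrho(E_{i\alpha})w+\sum_{\alpha'}\mathrm d\varrho(E_{i\alpha'})\int s^{\alpha'}b_\alpha(f-w).
\]
We solve this for $\mathrm d\varrho(E_{i\alpha})w$ and substitute the result in \eqref{eq:riesz1}:
\[
  w=R_0w-\sum_{i,\alpha}R_{i\alpha}\int(\partial_ib_\alpha)f
  -\sum_{i,\alpha,\alpha'}R_{i\alpha}\,\mathrm d\varrho(E_{i\alpha'})\int s^{\alpha'}b_\alpha(f-w).
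\]
The first two terms have norm at most $C\kappa_m$ by \eqref{eq:small}. In the third, we use the bound in \eqref{eq:riesz1} and expand $f-w$ in martingale differences. The $l$th difference has mean zero on cubes where the Lipschitz function $s^{\alpha'}b_\alpha$ oscillates by $O(2^{-l})$. Therefore
\[
  \Big\|\fint_QF\Big\|\leq C\kappa_m+C\sum_{l\geq1}2^{-l}\fint_Q\|\D_{m+l}F\|.
\]
Raising this to the power $q$, using Jensen's inequality and averaging over $Q$, we obtain
\begin{equation}\label{eq:key}
  \|\E_mF\|_q^q\leq C\kappa_m^q+C\sum_{l\geq1}2^{-l}\|\D_{m+l}F\|_q^q.
\end{equation}

\emph{Step 3: absorption.} For $\rho\in[\frac34,1)$, let $\Sigma:=\sum_{m\geq0}\rho^m\|\E_mF\|_q^q$. This is finite because $\|F(t)\|\leq2$. Since $\sum_{l\geq1}(2\rho)^{-l}\leq2$, \eqref{eq:key} gives
\[
  \Sigma\leq C\sum_{m\geq0}\rho^m\kappa_m^q+C\sum_{k\geq1}\rho^k\|\D_kF\|_q^q.
\]
On the other hand, (U3) gives
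\[
  \sum_{k\geq1}\rho^k\|\D_kF\|_q^q=(1-\rho)\sum_{m\geq1}\rho^m\sum_{k=1}^m\|\D_kF\|_q^q\leq C(1-\rho)\Sigma.
\]
The constants do not depend on $\rho$. We fix $\rho$ so close to $1$ that this term can be absorbed. Then we fix $0<\theta\leq1/(2N)$ with $\rho2^{N^2\theta q}<1$. Since $\kappa_m\leq(2^{N^2m}|u|)^\theta$, it follows that $\Sigma\leq C|u|^{\theta q}$. In particular,
\[
  \|\E_mF\|_q\leq C(4/3)^m|u|^\theta\qquad(m\geq0).
\]
Finally,
\[
  \int aF=\int a\,\E_0F+\sum_{m\geq1}\int(a-\E_{m-1}a)\D_mF,
\]
and $\|a-\E_{m-1}a\|_\infty\leq C2^{-m}\|a\|_{\Lip}$. The series is therefore bounded by $C\|a\|_{\Lip}|u|^\theta$. The lemma follows by the density of smooth vectors.
\end{proof}

\section{The gain over many scales}\label{sec:many}

On $G=G_N$, put $\psi^k:=\phi_{2^{-k-1}}-\phi_{2^{-k}}$.

\begin{lemma}\label{lem:many}
Let $U$ be an approximate representation of $G_N$ on a UMD space $Y$. There are $\theta>0$ and an integer $A\geq N$ such that
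\[
  \Big\|\sum_{j\in\cJ}U_j(\mu_{a^j}*\psi^k)\Big\|\leq C2^{-\theta k}\max_{j\in\cJ}\|a^j\|_{\Lip}
\]
for all $k\geq1$, all finite sets $\cJ$ of integers $j\geq Ak$, and all scalar Lipschitz functions $a^j$. If $U$ is a representation, $\cJ$ may be any finite subset of $\N$.
\end{lemma}

\begin{proof}
Assume that $\|a^j\|_{\Lip}\leq1$. The functions $\nu^j:=\mu_{a^j}*\psi^k$ have integral zero and are supported in a fixed ball $B$. They satisfy $\|\nu^j\|\leq C$ and $\|\nu^j\|_{1,1}\leq C2^{Nk}$. Let
\[
  \chi:=\phi_{1/\Lambda}-\phi_\Lambda,\qquad\Lambda:=2^{(N+1)k}.
\]
By \eqref{eq:G2} and \eqref{eq:G3}, $\|\nu^j-\chi*\nu^j*\chi\|\leq C2^{-k}$. These differences have integral zero, and their support radii and $(1,1)$-norms are at most $2^{O(k)}$. By Lemma \ref{lem:log}, replacing $\nu^j$ by $\chi*\nu^j*\chi$ changes our sum by at most $Ck2^{-k}$.

For unit vectors $y\in Y$ and $y^*\in Y^*$, let
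\[
  H_j(g):=U_j([g]*\chi)y,\qquad H_j^*(g):=U_j(\chi*[g^{-1}])^*y^*.
\]
Fix a ball $B'$ that contains $B_1$ and $B_1B$. Since $\chi$ has integral zero, Lemma \ref{lem:log} shows that, for every choice of signs,
\begin{equation}\label{eq:H}
  \Big\|\sum_{j\in\cJ}\varepsilon_jH_j(g)\Big\|+\Big\|\sum_{j\in\cJ}\varepsilon_jH_j^*(g)\Big\|\leq Ck\qquad(g\in B').
\end{equation}
For $g\in B_1$ and $h\in B$, integration of \eqref{eq:AR} gives
\[
  |\pair{H_j(gh)}{H_j^*(g)}-\pair{U_j(\chi*[h]*\chi)y}{y^*}|\leq2^{O(k)}2^{-j},
\]
provided that $j\geq Ak$ and $A$ is large. For large $A$, these errors have sum at most $C2^{-k}$. For a representation, they vanish for all $j$. Integrating against $\nu^j(h)$ and averaging over $g$, we see that it remains to estimate
\begin{equation}\label{eq:common}
  \fint_{B_1}\sum_{j\in\cJ}\Big\langle\int H_j(gh)\nu^j(h)\ud h,H_j^*(g)\Big\rangle\ud g.
\end{equation}

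Let $\Rad Y$ be the space of sums $\sum_{j\in\cJ}\varepsilon_jy_j$ with the $L^2$ norm, and let $Z:=L^2(G;\Rad Y)$. Then $\beta_Z\leq\beta_Y$, and $(\pi(h)H)(g):=H(gh)$ is an isometric representation on $Z$. Let $a(t)\in\bL(Z)$ multiply the $j$th coefficient by $a^j(t)$. The contraction principle gives $\|a\|_{\Lip}\leq C$. With
\[
  H:=1_{B'}\sum_j\varepsilon_jH_j\in Z,\qquad
  \tilde H:=\int_{Q_0}a(t)\pi(P_N(t))\pi(\psi^k)H\ud t,
\]
the expression \eqref{eq:common} equals
\[
  \fint_{B_1}\E\Big\langle\tilde H(g),\sum_j\varepsilon_jH_j^*(g)\Big\rangle\ud g.
\]
Now $\pi(\psi^k)=\int(\pi(u)-I)\psi^k(u)\ud u$, where $|u|\leq2^{-k}$ on the support of $\psi^k$. Hence Lemma \ref{lem:smooth} gives $\|\tilde H\|_Z\leq C2^{-\theta k}\|H\|_Z$. By \eqref{eq:H}, the modulus of \eqref{eq:common} is at most $Ck^22^{-\theta k}$. Decreasing $\theta$ finishes the proof.
\end{proof}

\section{Conclusion of the proof of Theorem \ref{thm:nil}}\label{sec:concl}

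Replacing the norm of $Y$ by $\sup_g\|\pi(g)y\|$, we may assume that $\pi$ is isometric. Dilating $t$, we may assume that $R=1$. Replacing $P$ by $P(0)^{-1}P$, we may assume that $P(t)=\sum_{0<|\alpha|\leq DS}t^\alpha v_\alpha$ in exponential coordinates.

Let $N:=\max(1,DS^2)$, and put $v_\alpha:=0$ for $|\alpha|>DS$. A commutator of the $v_\alpha$ of total weight greater than $N$ either contains a zero entry or has length greater than $S$, so it vanishes. Hence $e_\alpha\mapsto v_\alpha$ defines a homomorphism $h:G_N\to G$, and $h\circ P_N=P$. Then $U:=\pi\circ h$ is an isometric representation of $G_N$, and
\[
  \int_{Q_0}a^j(t)\pi(P(2^{-j}t))\ud t=U_j(\mu_{a^j}).
\]

Let the $a^j$ satisfy \eqref{eq:amp}. Take $\theta$ from Lemma \ref{lem:many}, and put $k_0:=\lceil\theta^{-1}\log_2\lambda\rceil$. In the strong operator topology,
\[
  \sum_{j\in\cJ}U_j(\mu_{a^j})=\sum_{j\in\cJ}U_j(\mu_{a^j}*\phi_{2^{-k_0}})+\sum_{k\geq k_0}\sum_{j\in\cJ}U_j(\mu_{a^j}*\psi^k).
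\]
The functions in the first sum have integral zero, bounded supports, bounded $L^1$ norms, and $(1,1)$-norms at most $C2^{Nk_0}$. By Lemma \ref{lem:log}, this sum has norm at most $Ck_0$. By Lemma \ref{lem:many}, the second sum has norm at most $C\lambda\sum_{k\geq k_0}2^{-\theta k}\leq C$. This is \eqref{eq:goal} with $j_*=0$, and Lemma \ref{lem:kernel} proves Theorem \ref{thm:nil}. \qed

\section{On the extension to variable coefficients}\label{sec:var}

We now prove Theorem \ref{thm:CNSW}. Let $Y:=L^p(\R^d;X)$. Constants may depend on $\gamma$, $p$ and $\beta_X$.

We first make the family global. Choose $m_0$ so that the $\X_\alpha$ with $|\alpha|\leq m_0$ and their commutators span $\R^d$ throughout a neighbourhood of $x_0$. In this neighbourhood, take smooth cut-offs $\zeta_1,\zeta_2,\zeta_3$ such that $\zeta_3=1$ near $x_0$, $\zeta_2=1$ near $\supp\zeta_3$, and $\zeta_1=1$ near $\supp\zeta_2$. For $0<|\alpha|\leq m_0+d$, put
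\[
  \tilde\X_\alpha:=\begin{cases}\zeta_2\X_\alpha+(1-\zeta_2)\partial_i,&\alpha=(m_0+i,0,\dots,0),\ 1\leq i\leq d,\\ \zeta_1\X_\alpha,&\text{otherwise.}\end{cases}
\]
Let $\Gamma_t:=\exp(\sum t^\alpha\tilde\X_\alpha)$, and replace $\gamma_t$ by $\Gamma_t+\zeta_3(\gamma_t-\Gamma_t)$. This does not change $\gamma_t$ near $x_0$. The new family equals $\Gamma_t+O(|t|^{m_0+d+1})$, so its fields of order at most $m_0+d$ are the $\tilde\X_\alpha$. It is therefore curved at every point: on $\supp\zeta_2$ by the choice of $m_0$, and elsewhere because the $\partial_i$ occur among its fields. For large $x$, it is a translation.

By compactness, there is now an integer $\kappa\geq1$ such that the commutators of weight at most $\kappa$ span $\R^d$ uniformly in $x$. The same holds, uniformly for small $t_0$, for the families
\[
  \gamma^{t_0}_t:=\gamma_{t_0+t}\circ\gamma_{t_0}^{-1}.
\]
All estimates in the next two lemmas are uniform over these families.

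Fix $N:=\kappa+2$. Let $v\mapsto\X_v$ be the linear map on $G_N$ that takes each commutator of the $e_\alpha$ of weight at most $N$ to the same commutator of the $\X_\alpha$. For a diffeomorphism $\Phi$, define an isometry of $Y$ by
\[
  W(\Phi)f:=J_\Phi\cdot(f\circ\Phi),\qquad J_\Phi:=|\det D\Phi|^{1/p}.
\]
Then $W(\Phi)W(\Psi)=W(\Psi\circ\Phi)$. Put $U(v):=W(\exp\X_v)$.

If $\Phi$ and $\Psi$ are close to the identity in $C^1$, then so are the maps $\Theta^\sigma:=(1-\sigma)\Psi+\sigma\Phi$, $0\leq\sigma\leq1$. For smooth $f$,
\begin{equation}\label{eq:compare}
  W(\Phi)f-W(\Psi)f=(J_\Phi-J_\Psi)f\circ\Phi+J_\Psi\int_0^1(\Phi-\Psi)\cdot(\nabla f)\circ\Theta^\sigma\ud\sigma.
\end{equation}
In particular, the left side has norm at most $C\|\Phi-\Psi\|_{C^1}\|f\|_{W^{1,p}}$.

\begin{lemma}\label{lem:approx}
The map $U$ is an approximate representation of $G_N$ on $Y$. Moreover, if $B$ is a fixed ball and $j$ is large, then
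\begin{align}
  \|U_j(g)U_j(h)f-U_j(gh)f\|_p&\leq C2^{-(N+1)j}\|f\|_{W^{1,p}}&&(g,h\in B),\label{eq:pointwise}\\
  \|U_j(\nu)\partial_if\|_p&\leq C2^{\kappa j}\|\nu\|_{1,1}\|f\|_p&&(\nu\in C_c^\infty(B)).\label{eq:derivative}
\end{align}
\end{lemma}

\begin{proof}
For $v,w$ in a small ball $B_c$, let
\[
  \Phi:=\exp(\X_v)\circ\exp(\X_w),\qquad\Psi:=\exp(\X_{wv}).
\]
Thus $W(\Phi)=U(w)U(v)$ and $W(\Psi)=U(wv)$. Write $w=\delta_\rho g'$ and $v=\delta_\rho h'$, with $g',h'\in B_1$ and $\rho\leq c$. The difference $\mathcal E:=\Phi-\Psi$ is a smooth function of $(\rho,g',h',x)$ with bounded derivatives. It vanishes when $g'=0$. By the Baker--Campbell--Hausdorff formula, it also vanishes to order $N+1$ at $\rho=0$. Hence
\begin{equation}\label{eq:BCH}
  |\mathcal E|+|\nabla_x\mathcal E|+|\nabla_{h'}\mathcal E|\leq C\rho^{N+1}|g'|.
\end{equation}
Together with \eqref{eq:compare}, this proves \eqref{eq:pointwise}.

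Let $v'$ denote the coordinates of $v$ of weight at most $\kappa$. At $v=w=0$, the derivatives of $\Theta^\sigma(x)$ in these coordinates are the corresponding commutators, evaluated at $x$. For small $c$, the derivative in $v'$ is therefore uniformly surjective. It follows that $(\partial_if)\circ\Theta^\sigma$ is a linear combination of the $v'$-derivatives of $f\circ\Theta^\sigma$, with coefficients bounded in $C^1$. Integration by parts and Minkowski's inequality give
\begin{equation}\label{eq:parts}
  \Big\|\int\mathcal A(v,\cdot)\,(\partial_if)\circ\Theta^\sigma\ud v\Big\|_p
  \leq C\|f\|_p\int\sup_x(|\mathcal A|+|\nabla_{v'}\mathcal A|)\ud v
\end{equation}
for every smooth amplitude $\mathcal A(v,x)$ supported in $v\in B_c$.

Let $r:=2^{-j}$, and note that $\|\nu_r\|+\|\nabla_{v'}\nu_r\|_{L^1}\leq Cr^{-\kappa}\|\nu\|_{1,1}$. Taking $w=0$ and $\mathcal A=\nu_r(v)J_\Psi$ in \eqref{eq:parts}, we get \eqref{eq:derivative}.

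Next, let $g\in B_\lambda$ and $\nu\in C_c^\infty(B_\lambda)$, and suppose that $\rho:=\lambda r\leq c$. With $w:=\delta_rg$,
\[
  U_j(g)U_j(\nu)-U_j([g]*\nu)=\int(W(\Phi)-W(\Psi))\nu_r(v)\ud v.
\]
By \eqref{eq:BCH},
\[
  |\mathcal E|+|\nabla_x\mathcal E|\leq C\rho^{N+1}|g|,\qquad|\nabla_{v'}\mathcal E|\leq C\rho^{N+1-\kappa}|g|.
\]
Insert \eqref{eq:compare} in the integral. Its first term is estimated directly, and its second term by \eqref{eq:parts}, with $\mathcal A$ a component of $\nu_rJ_\Psi\mathcal E$. The resulting bound for the operator norm is
\[
  C\lambda^{N+1}r^{N+1-\kappa}|g|\,\|\nu\|_{1,1}.
\]
This proves the estimate for the first term in \eqref{eq:AR}, if $b$ is large. The adjoint of $U(v)$ is the operator $U(v^{-1})$ formed on $L^{p'}(\R^d;X^*)$, so the estimate for the second term follows by duality. The other requirements of Definition \ref{def:approx} are immediate.
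\end{proof}

Write
\[
  T_j(a):=\int_{Q_0}a(t)W(\gamma_{2^{-j}t})\ud t.
\]
The nilpotent model describes $T_j(a)$ only up to a certain frequency. To treat higher frequencies, we subdivide the parameter domain.

\begin{lemma}\label{lem:remainder}
There are $\theta>0$ and $j_*=j_*(\gamma)$ such that
\[
  \|T_j(a)-U_j(\mu_a*\phi_s)\|\leq Cs^\theta\|a\|_{\Lip}\qquad(j\geq j_*,\ 2^{-j/N}\leq s\leq1).
\]
\end{lemma}

\begin{proof}
Assume that $\|a\|_{\Lip}\leq1$. The measure $\sigma:=\mu_a-\mu_a*\phi_s$ is supported in a fixed ball $B$. Let $\pi$ be the representation of $G_N$ by right translations on $L^2(G_N;Y)$. By Lemma \ref{lem:smooth}, $\|\pi(\sigma)\|\leq Cs^\theta$. Put $H(g):=1_{B_1B}(g)U_j(g)f$. For $g\in B_1$, \eqref{eq:pointwise} gives
\[
  \|U_j(\sigma)f\|_p=\|U_j(g)U_j(\sigma)f\|_p\leq\|(\pi(\sigma)H)(g)\|_p+C2^{-(N+1)j}\|f\|_{W^{1,p}}.
\]
We take the $L^2$ norm in $g\in B_1$. By \eqref{eq:expansion} and \eqref{eq:compare}, $T_j(a)f$ and $U_j(\mu_a)f$ also differ by at most $C2^{-(N+1)j}\|f\|_{W^{1,p}}$. Therefore
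\begin{equation}\label{eq:low}
  \|T_j(a)f-U_j(\mu_a*\phi_s)f\|_p\leq Cs^\theta\|f\|_p+C2^{-(N+1)j}\|f\|_{W^{1,p}}.
\end{equation}

Let $S_i$ be convolution on $\R^d$ with a smooth, compactly supported approximate identity at scale $2^{-Ni}$, and let $\Delta_i:=S_{i+1}-S_i$. Then $\|S_if\|_{W^{1,p}}\leq C2^{Ni}\|f\|_p$. Also $\Delta_if=\sum_l\partial_lf_l$ with $\|f_l\|_p\leq C2^{-Ni}\|f\|_p$. Since $\|\mu_a*\phi_s\|_{1,1}\leq Cs^{-N}\leq C2^j$ and $\kappa+1=N-1$, \eqref{eq:derivative} gives
\begin{equation}\label{eq:high}
  \|U_j(\mu_a*\phi_s)\Delta_i\|\leq C2^{(N-1)j-Ni}.
\end{equation}
Using \eqref{eq:low} and \eqref{eq:high} with $i=j$ and $s=2^{-j/N}$, we find that
\begin{equation}\label{eq:diagonal}
  \|T_j(a)\Delta_j\|\leq C2^{-\theta j/N}.
\end{equation}
This holds uniformly for all families $\gamma^{t_0}$ with $t_0\in2^{-j_*}Q_0$, if $j_*$ is large.

For $i\geq j$, divide $2^{-j}Q_0$ into cubes $t_0+2^{-i}Q_0$. Then $T_j(a)$ is the average, over these cubes, of the operators
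\[
  W(\gamma_{t_0})\int_{Q_0}a(2^jt_0+2^{j-i}t)\,W(\gamma^{t_0}_{2^{-i}t})\ud t.
\]
The new amplitudes have Lipschitz norm at most $1$. We apply \eqref{eq:diagonal} to each $\gamma^{t_0}$, with $i$ in place of $j$, and obtain
\begin{equation}\label{eq:sobolev}
  \|T_j(a)\Delta_i\|\leq C2^{-\theta i/N}\qquad(i\geq j).
\end{equation}
Finally, $I=S_j+\sum_{i\geq j}\Delta_i$ strongly. We use \eqref{eq:low} on the first term, and \eqref{eq:high} and \eqref{eq:sobolev} on the others. The total is at most $C(s^\theta+2^{-j}+2^{-\theta j/N})\leq Cs^\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CNSW}]
Since $J_{\gamma_t}=1+O(|t|)$ and $|t||K(t)|$ is integrable near the origin, we may replace $f\circ\gamma_t$ by $W(\gamma_t)f$. By Lemma \ref{lem:kernel}, it is then enough to prove that $\|\sum_{j\in\cJ}T_j(a^j)\|\leq C\log\lambda$ under \eqref{eq:amp}, for $\cJ\subset[j_*,\infty)$.

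Let $A$ be as in Lemma \ref{lem:many}, and let $\theta$ be small enough for both Lemma \ref{lem:many} and Lemma \ref{lem:remainder}. Put $k_0:=\lceil\theta^{-1}\log_2\lambda\rceil$. The terms with $j<Ak_0$ contribute at most $Ck_0$. For the others, put $k_j:=\lfloor j/A\rfloor$ and write
\begin{align*}
  T_j(a^j)={}&U_j(\mu_{a^j}*\phi_{2^{-k_0}})+\sum_{k_0\leq k<k_j}U_j(\mu_{a^j}*\psi^k)\\
  &+\big(T_j(a^j)-U_j(\mu_{a^j}*\phi_{2^{-k_j}})\big).
\end{align*}
We sum the three parts over $j$. Lemma \ref{lem:log} bounds the first by $Ck_0$. In the second, every pair $(j,k)$ satisfies $j\geq Ak$, so Lemma \ref{lem:many} gives the bound $C\lambda\sum_{k\geq k_0}2^{-\theta k}\leq C$. Since $A\geq N$, Lemma \ref{lem:remainder} applies to the third part with $s=2^{-k_j}$, and gives the bound $C\lambda\sum_{j\geq Ak_0}2^{-\theta k_j}\leq C$. The total is at most $C\log\lambda$.

The theorem follows with $R_0:=2^{-j_*}$ and with $\mathcal O$ a neighbourhood of $x_0$ on which $\zeta_3=1$.
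\end{proof}

\begin{remark}
Estimate \eqref{eq:sobolev} says that an average over a curved family of submanifolds gains a positive fraction of a derivative in $L^p(\R^d;X)$, for every UMD space $X$. The exponent that our proof provides depends on $X$, and we do not know its best value.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Bou83}
J.~Bourgain.
\newblock Some remarks on Banach spaces in which martingale difference sequences are unconditional.
\newblock {\em Ark. Mat.}, 21:163--168, 1983.

\bibitem{Bou86}
J.~Bourgain.
\newblock Vector-valued singular integrals and the $H^1$-BMO duality.
\newblock In {\em Probability theory and harmonic analysis (Cleveland, 1983)}, pages 1--19. Dekker, 1986.

\bibitem{Burk}
D.~L. Burkholder.
\newblock A geometric condition that implies the existence of certain singular integrals of Banach-space-valued functions.
\newblock In {\em Conference on harmonic analysis in honor of Antoni Zygmund}, pages 270--286. Wadsworth, 1983.

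\bibitem{CJOW}
J.~Chang, Y.~Jiao, A.~Os\k{e}kowski, and L.~Wu.
\newblock A variation norm Carleson theorem for Walsh--Fourier series in UMD spaces.
\newblock Preprint, arXiv:2611.40923, 2026.

\bibitem{Christ}
M.~Christ.
\newblock Hilbert transforms along curves. I. Nilpotent groups.
\newblock {\em Ann. of Math. (2)}, 122:575--596, 1985.

\bibitem{CNSW}
M.~Christ, A.~Nagel, E.~M. Stein, and S.~Wainger.
\newblock Singular and maximal Radon transforms: analysis and geometry.
\newblock {\em Ann. of Math. (2)}, 150:489--577, 1999.

\bibitem{CW}
R.~R. Coifman and G.~Weiss.
\newblock {\em Transference methods in analysis}.
\newblock CBMS Regional Conference Series 31. Amer. Math. Soc., 1977.

\bibitem{DR}
J.~Duoandikoetxea and J.~L. Rubio de Francia.
\newblock Maximal and singular integral operators via Fourier transform estimates.
\newblock {\em Invent. Math.}, 84:541--561, 1986.

\bibitem{Fig}
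T.~Figiel.
\newblock Singular integral operators: a martingale approach.
\newblock In {\em Geometry of Banach spaces (Strobl, 1989)}, pages 95--110. Cambridge Univ. Press, 1990.

\bibitem{HL}
G.~Hong and H.~Liu.
\newblock Vector-valued Hilbert transforms along curves.
\newblock {\em Banach J. Math. Anal.}, 10:430--450, 2016.

\bibitem{Aniso}
T.~Hyt\"onen.
\newblock Anisotropic Fourier multipliers and singular integrals for vector-valued functions.
\newblock {\em Ann. Mat. Pura Appl. (4)}, 186:455--468, 2007.

\bibitem{A2}
T.~Hyt\"onen.
\newblock The sharp weighted bound for general Calder\'on--Zygmund operators.
\newblock {\em Ann. of Math. (2)}, 175:1473--1506, 2012.

\bibitem{Sense}
T.~Hyt\"onen.
\newblock On the sense of convergence in the dyadic representation theorem.
\newblock Preprint, arXiv, January 2024.

\bibitem{HNVW1}
T.~Hyt\"onen, J.~van Neerven, M.~Veraar, and L.~Weis.
\newblock {\em Analysis in Banach spaces. Vol. I}.
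\newblock Springer, 2016.

\bibitem{HNVW3}
T.~Hyt\"onen, J.~van Neerven, M.~Veraar, and L.~Weis.
\newblock {\em Analysis in Banach spaces. Vol. III}.
\newblock Springer, 2023.

\bibitem{LS}
T.~de~Laat and M.~de~la Salle.
\newblock Actions of higher rank groups on uniformly convex Banach spaces.
\newblock Preprint, arXiv, 2023.

\bibitem{Laf}
V.~Lafforgue.
\newblock Propri\'et\'e (T) renforc\'ee banachique et transformation de Fourier rapide.
\newblock {\em J. Topol. Anal.}, 1:191--206, 2009.

\bibitem{LN}
V.~Lafforgue and A.~Naor.
\newblock Vertical versus horizontal Poincar\'e inequalities on the Heisenberg group.
\newblock {\em Israel J. Math.}, 203:309--339, 2014.

\bibitem{Li}
K.~Li.
\newblock The $T1$ theorem under Dini regularity.
\newblock Preprint, arXiv:2611.30870, 2026.

\bibitem{Opp}
I.~Oppenheim.
\newblock Banach property (T) for $\mathrm{SL}_n(\mathbb Z)$ and its applications.
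\newblock {\em Invent. Math.}, 234:893--930, 2023.

\bibitem{Pis}
G.~Pisier.
\newblock Martingales with values in uniformly convex spaces.
\newblock {\em Israel J. Math.}, 20:326--350, 1975.

\bibitem{RS1}
F.~Ricci and E.~M. Stein.
\newblock Harmonic analysis on nilpotent groups and singular integrals. I. Oscillatory integrals.
\newblock {\em J. Funct. Anal.}, 73:179--194, 1987.

\bibitem{RS2}
F.~Ricci and E.~M. Stein.
\newblock Harmonic analysis on nilpotent groups and singular integrals. II. Singular kernels supported on submanifolds.
\newblock {\em J. Funct. Anal.}, 78:56--84, 1988.

\bibitem{RdF}
J.~L. Rubio de Francia.
\newblock Martingale and integral transforms of Banach space valued functions.
\newblock In {\em Probability and Banach spaces (Zaragoza, 1985)}, Lecture Notes in Math. 1221, pages 195--222. Springer, 1986.

\bibitem{RRT}
J.~L. Rubio de Francia, F.~J. Ruiz, and J.~L. Torrea.
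\newblock Calder\'on--Zygmund theory for operator-valued kernels.
\newblock {\em Adv. Math.}, 62:7--48, 1986.

\bibitem{SW}
E.~M. Stein and S.~Wainger.
\newblock Problems in harmonic analysis related to curvature.
\newblock {\em Bull. Amer. Math. Soc.}, 84:1239--1295, 1978.

\end{thebibliography}

\end{document}
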